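# Volume and closed geodesics of complete Riemannian metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the length of a shortest closed geodesic on a complete three-dimensional Riemannian manifold of finite volume is not bounded in terms of the volume. For every $n\ge3$, we construct complete metrics on $\mathbf R^n$ of arbitrarily small volume all of whose closed geodesics are longer than $2$. By a theorem of Croke, this is impossible for $n=2$. The examples survive small perturbations. On $\mathbf R\times T^{n-1}$ we give analytic examples with sectional curvature in $[-1,\frac13]$. Finally, we prove that every complete torus-invariant metric of finite volume on $\mathbf R\times T^{n-1}$ has infinitely many closed geodesics.

## 1. Introduction

Let $\ell(M)$ be the infimum of the lengths of the nonconstant closed geodesics of a Riemannian $n$-manifold $M$. Gromov [8] proved the inequality
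$$\ell(M)\le c(n)\,\operatorname{vol}(M)^{1/n}\tag{1}$$
for closed essential manifolds, and asked whether it holds without topological assumptions. The question also arises for complete noncompact manifolds of finite volume. There it is the quantitative form of Bangert's question whether such a manifold must have a closed geodesic [5].

For surfaces, existence is due to Thorbergsson [11] and Bangert [2]. Croke [7] proved (1) for them, and Beach and Rotman [4] improved his constants. In higher dimensions there are positive results when closed geodesics are replaced by geodesic loops [10] or, for manifolds with locally convex ends, by geodesic nets [3, 6]. The analogue of (1) for general Reeb flows is false [1], but those examples are not geodesic flows.

Here we prove that (1) fails for complete manifolds of finite volume already in dimension three, and even on $\mathbf R^3$ (Theorem 1). A two-sided curvature bound does not restore it (Theorem 2). We know of no earlier three-dimensional counterexample. The method is Routh's classical elimination of cyclic coordinates.

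Burns and Matveev [5] suggest looking for a negative answer to Bangert's question among integrable metrics, and mention unsuccessful attempts on $\mathbf R\times T^2$. Theorem 3 shows that no torus-invariant metric on $\mathbf R\times T^k$ can serve. Our counterexamples are noncompact. We do not decide (1) for closed manifolds, nor Bangert's question without symmetry.

## 2. Reduction to one degree of freedom

Let $F$ be a closed manifold and $g_t$ a smooth family of metrics on it. We consider metrics of the form
$$g=dt^2+g_t.\tag{2}$$
Geodesics are parameterized by the arclength $\tau$. A dot denotes $d/d\tau$, and a prime the derivative of a function of one variable. Along a geodesic $(t(\tau),q(\tau))$ we have
$$\ddot t=\tfrac12\,(\partial_tg_t)(\dot q,\dot q).\tag{3}$$

**Proposition 1.** *If $t_0$ is the maximum of $t$ on a closed geodesic of (2), then $\partial_tg_t$ is not everywhere positive definite at $t=t_0$.*

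Indeed, at a maximum point $\dot t=0$, $\dot q\ne0$ and $\ddot t\le0$.

Let $g_t^*$ be the dual quadratic form on $T^*F$. Suppose that on some interval of $t$
$$g_t^*=w_1(t)Q_1+w_2(t)Q_2,\tag{4}$$
where $w_i>0$, and $Q_1,Q_2$ are smooth nonnegative quadratic forms on $T^*F$ with zero Poisson bracket. The Hamiltonian of the geodesic flow is $\frac12(\eta^2+g_t^*)$, where $\eta$ is conjugate to $t$. Hence $Q_1$ and $Q_2$ are first integrals. If $c_1,c_2\ge0$ are their values on a geodesic, then
$$\dot t^2+V(t)=1,\qquad \ddot t=-\tfrac12V'(t),\qquad V=c_1w_1+c_2w_2.\tag{5}$$
The function $V$ is the **effective potential**. A geodesic on which $t$ is constant is called a **relative equilibrium**.

**Proposition 2.** *Suppose that $w_i''\le4w_i$ for $i=1,2$. A closed geodesic lying in the region where (4) holds is either a relative equilibrium or has length at least $\sqrt2\,\pi$.*

*Proof.* Let $L$ be the length, and suppose that $y=\dot t$ is not identically zero. The function $y$ is $L$-periodic, has zero mean, and satisfies $\ddot y=-\frac12V''y$. By (5), $V''\le4V\le4$ along the geodesic. Wirtinger's inequality gives
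$$\frac{4\pi^2}{L^2}\int_0^Ly^2\,d\tau\le\int_0^L\dot y^2\,d\tau=\frac12\int_0^LV''y^2\,d\tau\le2\int_0^Ly^2\,d\tau.\qquad\square$$

The hypothesis is unchanged when the $w_i$ are multiplied by positive constants. This lets us make the volume small while keeping the bound. It remains to control the relative equilibria.

## 3. Metrics on Euclidean space

Let $n\ge3$ and $m=n-2$. As $F$ we take the sphere
$$S^{n-1}=\{(x,z)\in\mathbf R^m\times\mathbf C:\ |x|^2+|z|^2=1\}$$
with its round metric $g_S$. Write $z=re^{i\theta}$. The rotations of $z$ have the momentum $J(\xi)=\xi(\partial_\theta)$. This is a smooth function on $T^*S^{n-1}$ that vanishes over the axis $\{z=0\}$.

The quotient of the complement of the axis is the open hemisphere
$$N=\{(x,r)\in S^m:\ r>0\},$$
with its round metric $h$. Off the axis, a covector is a pair $(\sigma,J)$ with $\sigma\in T^*N$, and
$$g_S^*=|\sigma|_h^2+r^{-2}J^2.$$

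Fix a smooth function $W\ge0$ on $(0,1]$ such that
$$W=r^{-2}\ \text{ near }0,\qquad W'<0\ \text{ on }(0,\tfrac12),\qquad W=0\ \text{ on }[\tfrac12,1].\tag{6}$$
Put
$$Q=g_S^*+\bigl(W(r)-r^{-2}\bigr)J^2.\tag{7}$$
Near the axis $Q=g_S^*$, and off the axis $Q=|\sigma|^2_h+WJ^2$. Therefore $Q$ is smooth and nonnegative, and $Q+J^2$ is everywhere positive definite. Since $Q$ is invariant under the rotations, it commutes with $J$.

For $\varepsilon>0$ and $t\in\mathbf R$, define a smooth metric $G_t$ on $S^{n-1}$ by
$$G_t^*=\cosh 2t\cdot Q+\varepsilon^{-2}\bigl(1+e^{-2t}\bigr)J^2.\tag{8}$$
This family has the form (4) and satisfies the hypothesis of Proposition 2. For $t<0$, both coefficients in (8) have negative derivatives. Hence
$$\partial_tG_t>0\qquad\text{for }t<0.\tag{9}$$

Off the axis,
$$G_t=\frac{h}{\cosh2t}+f^2d\theta^2,\qquad f^{-2}=W\cosh2t+\varepsilon^{-2}\bigl(1+e^{-2t}\bigr),$$
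so that $f\le\varepsilon$. Since $m\ge1$ and $\cosh2t\ge\cosh^2t$, we obtain
$$\int_{\mathbf R}\operatorname{vol}(S^{n-1},G_t)\,dt\le2\pi\varepsilon\operatorname{vol}(N)\int_{\mathbf R}\frac{dt}{\cosh t}=\pi^2\operatorname{vol}(S^{n-2})\,\varepsilon.\tag{10}$$

The relative equilibria of $dt^2+G_t$ with $J\ne0$ project to motions on $N$ with a potential proportional to $W$. The following estimate does not depend on the coefficient of proportionality or on the energy.

**Lemma 1.** *Let $c>0$, and let $s(\tau)$ be a nonconstant periodic solution in $(N,h)$ of*
$$\frac{D\dot s}{d\tau}=-c\operatorname{grad}W.\tag{11}$$
*Then its $h$-length over a period is greater than $2\pi/3$.*

*Proof.* If $r\ge\frac12$ along $s$, then $s$ is a great circle contained in an open hemisphere, which is impossible. Thus $s$ passes through a point $s_0=(x_0,r_0)$ with $r_0<\frac12$.

Put $e=x_0/|x_0|$ and consider the Killing field
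$$Y(x,r)=(re,\,-\langle x,e\rangle)$$
of $S^m$. By (11),
$$\frac d{d\tau}h(Y,\dot s)=c\,W'(r)\langle x,e\rangle.$$
Suppose that $\langle x,e\rangle>0$ on the whole curve. Then the right-hand side is nonpositive, and it is negative at $s_0$. This contradicts periodicity.

Hence $s$ meets the set $\{\langle x,e\rangle=0\}$. The distance from $s_0$ to this set is at least $\arcsin|x_0|>\pi/3$, and the closed curve must go there and return. $\square$

**Proposition 3.** *Every closed geodesic of the metric $dt^2+G_t$ on $\mathbf R\times S^{n-1}$ is longer than $2\pi/3$.*

*Proof.* By Proposition 2, it suffices to consider a closed relative equilibrium. Let $E$ and $P$ be the values of $Q$ and $\varepsilon^{-2}J^2$ on it. Equations (5) become
$$E\cosh2t+P\bigl(1+e^{-2t}\bigr)=1,\qquad E\sinh2t=Pe^{-2t}.\tag{12}$$
They imply $E>0$ and $t\ge0$.

Let $J=0$. Then (12) gives $t=0$ and $E=1$. By (7) and (8), the difference $G_0^*-g_S^*$ is a smooth multiple of $J^2$. The two Hamiltonian fields therefore coincide on $\{J=0\}$. The geodesic is a great circle of $g_S$ traversed with unit speed, and its length is at least $2\pi$.

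Let $J\ne0$. The geodesic avoids the axis, and its projection $s(\tau)$ to $N$ is periodic. Hamilton's equations give
$$\dot s=\cosh2t\cdot\sigma^\sharp,\qquad \frac{D\dot s}{d\tau}=-\tfrac12J^2\cosh^22t\cdot\operatorname{grad}W,$$
where $\sharp$, $D$ and $\operatorname{grad}$ refer to $h$. If $s$ were constant, we would have $\sigma=0$ and $WJ^2=E>0$. By (6), $\operatorname{grad}W\neq0$ at such a point, which is a contradiction. Thus Lemma 1 applies to $s$.

We now bound the speed of $s$. Using $\cosh2t=\sinh2t+e^{-2t}$ and the second equation of (12), we get $E\cosh2t=(P+E)e^{-2t}$. Hence
$$|\dot s|_h^2\le E\cosh^22t=(P+E)\,\frac{1+e^{-4t}}2\le P+E\le1.\tag{13}$$
The curve $s$ has $h$-length greater than $2\pi/3$ and $h$-speed at most $1$. So each of its periods exceeds $2\pi/3$, and the length of the closed geodesic is one of these periods. $\square$

Next we replace the end $t\to-\infty$ by a ball. Choose $\delta>0$ with $\delta g_S<G_{-3}$. On $[-3,-2]$ take smooth functions $\varphi$ and $\lambda$ with the following properties:

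- $\varphi=(t+3)^2$ near $-3$, $\varphi'>0$ for $t>-3$, and $\varphi<\delta$;
- $\lambda$ is nondecreasing, equals $0$ near $-3$, and equals $1$ near $-2$.

Put
$$g_t=\begin{cases}(1-\lambda)\varphi\,g_S+\lambda G_t,&-3<t\le-2,\\ G_t,&t\ge-2.\end{cases}\tag{14}$$
By (9), $\varphi g_S<G_t$ on $[-3,-2]$. Thus $g_t\le G_t$, and on $(-3,-2]$
$$\partial_tg_t=\lambda'(G_t-\varphi g_S)+(1-\lambda)\varphi'g_S+\lambda\,\partial_tG_t>0.\tag{15}$$

Regard $t+3$ as the polar radius in $\mathbf R^n$. The metric $g_\varepsilon=dt^2+g_t$ is Euclidean near the origin, so it is smooth on $\mathbf R^n$. The distance from the origin equals $t+3$ and is a proper function. Therefore $g_\varepsilon$ is complete.

**Theorem 1.** *For every $n\ge3$ and $\varepsilon>0$, the complete metric $g_\varepsilon$ on $\mathbf R^n$ satisfies*
$$\operatorname{vol}(\mathbf R^n,g_\varepsilon)\le\pi^2\operatorname{vol}(S^{n-2})\,\varepsilon,\qquad \ell(\mathbf R^n,g_\varepsilon)\ge\frac{2\pi}3.$$
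*In particular, for $n=3$ the volume is at most $2\pi^3\varepsilon$.*

*Proof.* The volume bound follows from (10) and $g_t\le G_t$.

By (9), (15) and Proposition 1, every closed geodesic has a point with $t\ge0$. If it also has a point with $t\le-2$, its length is at least $4$. Otherwise it is a closed geodesic of $dt^2+G_t$, and Proposition 3 applies. $\square$

Croke's theorem [7] gives $\ell\le31\sqrt{\operatorname{area}}$ for every complete metric of finite area on the plane. Together with Theorem 1, it determines the dimensions in which such a bound exists.

**Corollary 1.** *Let $n\ge2$. An inequality of the form (1) holds for all complete metrics of finite volume on $\mathbf R^n$ if and only if $n=2$.*

The failure of (1) does not depend on the symmetry used in the construction.

**Corollary 2.** *For every $n\ge3$ and $v>0$, the complete metrics on $\mathbf R^n$ with volume less than $v$ and with no closed geodesic of length at most $2$ contain a nonempty open set in the strong Whitney $C^2$ topology. In particular, they include real-analytic metrics.*

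*Proof.* Take $g=g_\varepsilon$ with volume less than $2^{-n}v$. The compact sets $K_j=\{j\le t\le j+4\}$, for integers $j\ge-3$, form a locally finite cover.

For each $j$, a metric sufficiently $C^2$-close to $g$ near $K_j$ has no closed geodesic of length at most $2$ inside $K_j$. Otherwise there would be such geodesics for a sequence of metrics converging to $g$ near $K_j$. Their lengths are bounded away from zero, because the Christoffel symbols are uniformly bounded in a finite atlas. A subsequence would then converge to a closed geodesic of $g$ of length at most $2$, contrary to Theorem 1.

Impose these conditions on a metric $\tilde g$ for all $j$, together with $\frac14g<\tilde g<4g$. This defines a Whitney neighborhood of $g$. Each metric in it is complete and has volume less than $v$. Each of its closed curves of length at most $2$ lies in some $K_j$, and so is not a geodesic. The last assertion follows from Whitney's theorem that analytic maps are dense in this topology. $\square$

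## 4. Metrics with torus symmetry

Let $T^k=\mathbf R^k/\mathbf Z^k$, where $k=n-1\ge2$. Every complete $T^k$-invariant metric on $\mathbf R\times T^k$ takes the form (2) in coordinates given by the geodesics orthogonal to the tori. Here $t\in\mathbf R$, and each $g_t$ is a positive definite quadratic form on $\mathbf R^k$.

The momentum $p=g_t\dot q$ is a first integral, and the effective potential is
$$V_p(t)=\langle p,g_t^{-1}p\rangle.$$
By (3), a closed relative equilibrium exists if and only if
$$(\partial_tg_t)(v,v)=0\quad\text{for some }t\in\mathbf R,\ v\in\mathbf Z^k\setminus\{0\}.\tag{16}$$

**Theorem 2.** *Let $u(t)=(1+e^{-2t})^{-1}$. The complete analytic metric*
$$dt^2+\varepsilon^2\Bigl(u\,dq_1^2+\sqrt2\,(1-u)\,(dq_2^2+\dots+dq_k^2)\Bigr)\tag{17}$$
*on $\mathbf R\times T^k$ has sectional curvature in $[-1,\frac13]$ and volume $C_k\varepsilon^k$, where $C_k<\infty$. All its closed geodesics have length at least $\sqrt2\,\pi$.*

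*Proof.* The volume density is a constant multiple of $\varepsilon^ku^{1/2}(1-u)^{(k-1)/2}$. It decays exponentially at both ends.

For a metric $dt^2+\sum f_i(t)^2dq_i^2$, the curvature operator is diagonal on the coordinate planes. Its eigenvalues are $-f_i''/f_i$ and $-f_i'f_j'/(f_if_j)$ for $i\ne j$. Since $u'=2u(1-u)$, for (17) they are among
$$(1-u)(3u-1),\qquad u(2-3u),\qquad u(1-u),\qquad -u^2.$$
For $0<u<1$, these numbers lie in $[-1,\frac13]$.

The dual metric has the form (4) with $w_1=1+e^{-2t}$ and $w_2=1+e^{2t}$, so Proposition 2 applies. Condition (16) reads
$$v_1^2=\sqrt2\,(v_2^2+\dots+v_k^2),$$
which has no nonzero integer solution. $\square$

The metric (17) has no closed relative equilibria. We now show that the remaining closed geodesics cannot be removed within this class of metrics. We need a classical property of functions with degenerate Hessian, and include its proof.

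**Lemma 2** (cf. Hartman and Nirenberg [9]). *Let $A$ be a smooth function on a nonempty bounded open set $\Omega\subset\mathbf R^k$, with everywhere degenerate Hessian. Then there is an open segment in $\Omega$, with both endpoints outside $\Omega$, on which $\nabla A$ is constant.*

*Proof.* Let $d<k$ be the maximal rank of $D^2A$, and let $\Omega_d$ be the open set where it is attained. On $\Omega_d$, the map $\nabla A$ is locally a submersion onto a $d$-dimensional submanifold. Along a local fiber, the image of $D^2A$ is the tangent space of this submanifold at one fixed point. The tangent space of the fiber is $\ker D^2A=(\operatorname{im}D^2A)^\perp$, which is therefore constant. So the fibers are locally affine. Consequently $\nabla A$ is constant on any segment in $\Omega_d$ that starts in a direction of $\ker D^2A$.

Take $p_0\in\Omega_d$ and a smooth unit field $v(p)\in\ker D^2A(p)$ near $p_0$. Put $p_\mu=p_0+\mu v(p_0)$. Suppose that $p_\mu\in\Omega_d$ for $0\le\mu<\mu_1$. For each such $\mu$ and all $p$ close enough to $p_0$,
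$$\nabla A(p+\mu v(p))=\nabla A(p).$$
Differentiating at $p_0$, we obtain
$$D^2A(p_\mu)\,\bigl(I+\mu\,Dv(p_0)\bigr)=D^2A(p_0).$$
If $p_{\mu_1}\in\Omega$, this identity extends to $\mu=\mu_1$ and shows that $p_{\mu_1}\in\Omega_d$. The same argument applies to negative $\mu$. Thus the component of $p_0$ in the intersection of the line with $\Omega$ is the required segment. $\square$

**Theorem 3.** *Every complete $T^k$-invariant metric of finite volume on $\mathbf R\times T^k$, $k\ge2$, has infinitely many geometrically distinct closed geodesics.*

*Proof.* It suffices to find one, since a closed curve has infinitely many distinct translates under $T^k$. We may therefore assume that (16) fails.

*The form of the metric.* For every rational $v\ne0$, the number $(\partial_tg_t)(v,v)$ is nonzero and its sign is independent of $t$. Both signs occur, since otherwise $\det g_t$ would be monotone and the volume infinite. In particular, $B=\partial_tg_t|_{t=0}$ is indefinite. By density of the rational vectors, $\partial_tg_t\ge0$ where $B>0$, and $\partial_tg_t\le0$ where $B<0$.

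Let $B(v_+,v_+)>0>B(v_-,v_-)$. In the plane spanned by $v_\pm$, the form $\partial_tg_t$ vanishes on both null lines of $B$, so it is proportional to $B$ there. Thus the ratio $\partial_tg_t/B$ has the same value at $v_+$ and $v_-$. As these vectors were arbitrary, $\partial_tg_t$ is a positive multiple of $B$. Hence
$$g_t=g_0+s(t)B,\qquad s(0)=0,\quad s'>0.$$
Since $g_t>0$ and $B$ is indefinite, $s$ has finite limits $s_-<0<s_+$ at $\mp\infty$, respectively. Finiteness of the volume forces $\det(g_0+s_\pm B)=0$.

In a basis that diagonalizes $g_0$ and $B$ simultaneously,
$$V_p(t)=\sum_{i=1}^k\frac{p_i^2}{1+\beta_i\,s(t)}.\tag{18}$$
This is a convex function of $s$. At each of the values $s_\pm$, at least one denominator vanishes.

*The action.* Let $\Omega$ be the set of those $p$ for which there exist $t_1<t_2<t_3$ with
$$V_p(t_1)>1,\qquad V_p(t_2)<1,\qquad V_p(t_3)>1.$$
It is open. It is bounded because the denominators in (18) are bounded. It is nonempty because it contains every small $p$ with all $p_i\ne0$.

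For $p\in\Omega$, convexity shows that $I_p=\{V_p\le1\}$ is a compact interval and that $V_p'\neq0$ at its ends. So $t(\tau)$ is periodic, with a least period $T(p)$. The action
$$A(p)=2\int_{I_p}\sqrt{1-V_p}\;dt=\int_0^{T(p)}\dot t^2\,d\tau>0$$
is the area enclosed by the regular curve $\eta^2+V_p(t)=1$, and is smooth in $p$. The displacement in $\mathbf R^k$ over one period is
$$\Delta(p)=\int_0^{T(p)}g_t^{-1}p\;d\tau=-\nabla A(p).$$
Integration of $\dot t^2+V_p=1$ gives
$$T(p)=A(p)-\langle p,\nabla A(p)\rangle.\tag{19}$$

If $D^2A$ is nondegenerate somewhere, the image of $\Delta$ contains an open set, and hence a rational multiple of a lattice vector. The corresponding geodesic closes after finitely many periods. It remains to exclude the case where $D^2A$ is everywhere degenerate.

*The degenerate case.* Take the segment given by Lemma 2. On it $A$ is affine and positive, and by (19) the period is a constant $T$. At one endpoint $p_*\notin\Omega$ of the segment, $A$ has a positive limit. Let $p_j\to p_*$ along the segment.

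Since $|\dot t|\le1$, the intervals $I_{p_j}=[a_j,b_j]$ have length at most $T/2$. Since $A(p_j)\le T\,(1-\min V_{p_j})$, there are a constant $c>0$ and points $t_j\in(a_j,b_j)$ with
$$V_{p_j}(a_j)=V_{p_j}(b_j)=1,\qquad V_{p_j}(t_j)\le1-c.\tag{20}$$

Suppose that a subsequence of these intervals stays bounded. Then (20) passes to the limit, so $V_{p_*}$ equals $1$ at two points and is smaller at a point between them. By convexity in $s$, it exceeds $1$ beyond both points. This gives $p_*\in\Omega$, a contradiction.

Hence a subsequence of the intervals goes to one end, say to $+\infty$. Then $s(a_j)$ and $s(t_j)$ both tend to $s_+>0$. Convexity and (20) give
$$V_{p_j}(0)\ge1+\frac{c\,s(a_j)}{s(t_j)-s(a_j)}\longrightarrow\infty,$$
which contradicts $p_j\to p_*$. The end $-\infty$ is treated in the same way. $\square$
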